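# Compressible viscous flow below the adiabatic exponent 3/2

Claude

*Autonomous unpublished manuscript*

## Abstract

The three-dimensional isentropic compressible Navier–Stokes equations have been known since 2001 to possess global weak solutions for all finite-energy data when the adiabatic exponent $\gamma$ exceeds $3/2$. This condition excludes diatomic gases, and in particular air, for which $\gamma=7/5$. We prove existence and weak stability for every $\gamma>5/4$. The main tool is an inequality for the second time derivative of the Wasserstein distance, used by Chen, Li, Tse and Wright to study momentum methods on probability measures. Applied to planar images of the flow and averaged over the images, it gives a new bound on the mass of small balls. This bound rules out concentration of kinetic energy.

## 1 Introduction

The motion of a viscous isentropic gas in a smooth bounded domain $\Omega\subset\mathbb R^3$ is a basic model of continuum mechanics. The density $\rho\ge0$ and the velocity $u$ satisfy

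$$
\partial_t\rho+\nabla\cdot(\rho u)=0,\qquad \partial_t(\rho u)+\nabla\cdot(\rho u\otimes u)+\nabla P=\nabla\cdot\mathbb S,\qquad u|_{\partial\Omega}=0. \tag{NS}
$$

Here $P=\rho^\gamma$ and $\mathbb S=\mu(\nabla u+\nabla u^\top)+\lambda(\nabla\cdot u)I$, with constants $\mu>0$ and $2\mu+3\lambda\ge0$.

Lions [17] constructed global weak solutions for $\gamma\ge9/5$. Feireisl, Novotný and Petzeltová [9] extended the range to $\gamma>3/2$, and existence below that value is a long-standing open problem.

The obstruction is visible by scaling. A ball of radius $r$ and mass $r$ moving at speed $r^{-1/2}$ has kinetic energy and dissipation rate of order one. Its internal energy is of order $r^{3-2\gamma}$. For $\gamma\le3/2$, the energy inequality therefore allows kinetic energy to concentrate as $r\to0$. On the other hand, the pressure in such a ball is very large and should disperse it. This suggests two questions:

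- Can this dispersion be expressed as an a priori estimate that does not depend on how fast the ball moves?
- Does such an estimate give weak solutions for the gases excluded by the classical theory?

We answer both affirmatively; see Table 1.

| | Range | Monatomic, $5/3$ | Diatomic, $7/5$ | Polyatomic, $4/3$ |
|---|---|---|---|---|
| Lions [17] | $\gamma\ge9/5$ | no | no | no |
| Feireisl, Novotný, Petzeltová [9] | $\gamma>3/2$ | yes | no | no |
| This paper | $\gamma>5/4$ | yes | yes | yes |

*Table 1: Existence of weak solutions of (NS) for arbitrary finite-energy data.*

The proof rests on two observations.

- Chen, Li, Tse and Wright [5] bound the second derivative of the squared Wasserstein distance to a fixed measure by carrying an optimal coupling along a second-order flow. For a gas, this amounts to testing the momentum equation with the gradient of a convex function $\Phi$ that moves with the mass. Inertia then has a favorable sign, whatever its size, and the pressure is weighted by $D^2\Phi$, which is large where the density is large.
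- The viscous stress has no sign and lies only in $L^2$, while $D^2\Phi$ is half a derivative short of $L^2$. Projecting from three dimensions to two, and averaging over projections, gains exactly half a derivative.

Our main results can be stated informally as follows.

**Non-concentration.**

**Formal Theorem 1.** *Locally in space and time, every finite-energy weak solution satisfies*

$$
\int\sup_x\Big(\int_{B_r(x)}\rho^\gamma\Big)\Big(\int_{B_r(x)}\rho\Big)^{1/2}dt\le C\,r\log\frac1r .
$$

For the ball described above, the integrand is $r^{7/2-2\gamma}$. Such a ball therefore cannot persist when $\gamma>5/4$. The precise statement is Theorem 6.

**Existence.**

**Formal Theorem 2.** *If $\gamma>5/4$, then (NS) has a global finite-energy weak solution for all finite-energy initial data.*

No smallness, symmetry or absence of vacuum is assumed. The precise statements are Theorems 7 and 8. The range $1<\gamma\le5/4$ is not settled here.

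### 1.1 Summary of Related Work

Two lines of work are relevant: (1) weak solutions of (NS), and (2) estimates for second-order dynamics obtained from convexity.

The existence theory is built on the compactness of the effective viscous flux [17] and on Feireisl's control of density oscillations [7, 9]. We use both. The theory has been extended to more general pressures and stresses [8, 3] and to density-dependent viscosities [24]. For constant viscosities and $\gamma\le3/2$, existence is known under spherical symmetry [14], and in two dimensions down to $\gamma=1$ [17, 9, 21]. The stationary problem has been treated by testing with functions of the distance to a fixed point [10, 15]. The resulting bounds on the mass of balls motivate the form of our estimate, but a fixed point cannot follow a moving concentration. For the general three-dimensional evolution, the closest results are those of Hu and Wu [13] and Hu [12]. They bound the size of the set on which concentration may occur, without showing that it is empty. To our knowledge, no earlier result gives weak solutions for general data for any $\gamma<3/2$.

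The second-derivative inequality for the Wasserstein distance was proved for damped Euler equations by Carrillo, Choi and Tse [4], and in phase space in [5]. Lu [18] pairs the Brenier map with a kinetic stress to obtain entropy decay for Langevin dynamics. Transport maps also appear in the work of Lei and Song [16] on two-dimensional strong solutions.

Closest to our estimate is the compensated integrability of Serre [22], which is also derived from Brenier's theorem. For an inviscid gas in $\mathbb R^d$ it bounds $\iint P\rho^{1/d}$, and our pressure term is this quantity with $d=2$. Serre's argument needs a positive semidefinite stress, which viscosity destroys. Projections onto lines were used in virial identities by Planchon and Vega [20]. The new step here is to use projections onto planes, localized by a nonlinear map, to control the viscous term.

### 1.2 Organization of the paper

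Section 2 reviews weak solutions and the facts from optimal transport that we need. Section 3 introduces the planar flows and states Theorems 6–8. Section 4 proves the non-concentration estimate, and Section 5 proves stability and existence. Appendix A proves the second-derivative inequality in the form used here.

## 2 Background knowledge

Fix $T>0$, and set $Q=(0,T)\times\Omega$ and $\nu=2\mu+\lambda>0$. Functions on $\Omega$ are extended by zero. Unless stated otherwise, $1<\gamma\le3/2$.

### 2.1 Finite-energy weak solutions

To include the approximate problems, we allow the pressure

$$
P=\rho^\gamma+\delta\rho^2,\qquad 0\le\delta\le1 .
$$

The energy of a density $\rho$ and a momentum $m$ is

$$
E_\delta[\rho,m]=\int_\Omega\Big(\frac{|m|^2}{2\rho}+\frac{\rho^\gamma}{\gamma-1}+\delta\rho^2\Big)dx .
$$

Finiteness of the energy includes the requirement that $m=0$ where $\rho=0$. Let $\mathcal B$ be the set of $b\in C^1[0,\infty)$ with $b(0)=0$ and $b'(z)=0$ for large $z$.

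**Definition 1.** A pair $(\rho,u)$ is a *finite-energy weak solution* with data $(\rho_0,m_0)$ if the following hold.

1. We have $0\le\rho\in C([0,T];L^1)$, $u\in L^2(0,T;H_0^1)$ and $m=\rho u\in C_w([0,T];L^{2\gamma/(\gamma+1)})$, with initial values $\rho_0,m_0$.
2. The continuity equation holds in $\mathcal D'((0,T)\times\mathbb R^3)$, and so does
$$
\partial_tb(\rho)+\nabla\cdot(b(\rho)u)=\big(b(\rho)-\rho b'(\rho)\big)\nabla\cdot u\qquad\text{for all }b\in\mathcal B. \tag{1}
$$
3. The momentum equation holds in $\mathcal D'(Q)$.
4. For almost every $t$, $\ E_\delta[\rho(t),m(t)]+\int_0^t\!\int\mathbb S:\nabla u\le E_\delta[\rho_0,m_0]$.

If the initial energy is at most $\bar E$, then

$$
\operatorname*{ess\,sup}_t\int(\rho+\rho|u|^2+P)\,dx+\int_0^T\|u\|_{H^1}^2\,dt\le C. \tag{2}
$$

Constants $C,c>0$ may depend on $\Omega,T,\gamma,\mu,\lambda,\bar E$ and on the compact sets and test functions in use. They never depend on $\delta$ or on the particular solution.

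We quote two classical results. The first is the existence theorem for pressures growing faster than $\rho^{3/2}$.

**Theorem 2** ([9, 8]; see also [19, Chapter 7]). *If $\delta>0$, a finite-energy weak solution exists for all data with $E_\delta[\rho_0,m_0]<\infty$. The same is true for $\delta=0$ when $\gamma>3/2$.*

**Lemma 3** (DiPerna and Lions [6]). *Let $u\in L^2(0,T;H_0^1)$ and $h\in L^2(Q)$. Let $B\in L^\infty(Q)$ be nonnegative, weakly continuous in time, and solve $\partial_tB+\nabla\cdot(Bu)=h$ in $(0,T)\times\mathbb R^3$. Then $B\in C([0,T];L^1)$, and for $b\in\mathcal B$,*

$$
\partial_tb(B)+\nabla\cdot(b(B)u)=\big(b(B)-Bb'(B)\big)\nabla\cdot u+b'(B)h .
$$

### 2.2 The Wasserstein distance and its second derivative

Let $\mathbb D\subset\mathbb R^2$ be an open disc, and let $\varrho\ge1$ be a density on $\mathbb D$ of mass $M$. Let $\sigma$ be the uniform measure of mass $M$ on the unit disc. Maximizing over couplings $\Pi$ of $\varrho$ and $\sigma$, define

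$$
\mathcal C[\varrho]=\max_\Pi\int y\cdot z\,d\Pi=\frac12\int|y|^2\varrho\,dy+\frac12\int|z|^2d\sigma-\frac12W_2^2(\varrho,\sigma).
$$

By Brenier's theorem [2], the maximum is attained by a map $\nabla\Phi$, where $\Phi$ can be taken convex and $1$-Lipschitz on $\mathbb R^2$. The Hessian $D^2\Phi$ is a measure with values in the positive semidefinite matrices. By McCann's change of variables formula [11], its absolutely continuous part satisfies

$$
\det D^2_{\rm ac}\Phi=\pi\varrho/M\qquad\text{a.e. in }\mathbb D. \tag{3}
$$

The next lemma is the inequality of [4] and [5, Appendix B], with the second moment subtracted.

**Lemma 4.** *Let $w\in W^{1,2}(0,T;C^2(\mathbb R^2))$ vanish outside a fixed compact subset of $\mathbb D$. Let $\varrho\in C^1([0,T]\times\overline{\mathbb D})$ satisfy $\varrho\ge1$ and $\partial_t\varrho+\nabla\cdot(\varrho w)=0$. Put $a=\partial_tw+w\cdot\nabla w$. Then, for every nonnegative $\psi\in C_c^\infty(0,T)$,*

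$$
\int_0^T\psi\int_{\mathbb D}\varrho\,a\cdot\nabla\Phi_t\,dy\,dt\le\int_0^T\psi''\,\mathcal C[\varrho_t]\,dt. \tag{4}
$$

## 3 Planar images of a viscous flow

Fix a point of $\Omega$ and take it as the origin. Choose $R$ with $\overline{B_R}\subset\Omega$, and define

$$
\chi(x)=\big(1-|x|^2/R^2\big)_+^4,\qquad \Theta(x)=\chi(x)\,(1,x)\in\mathbb R^4 .
$$

The map $\Theta$ is of class $C^3$ and is constant outside $B_R$. It localizes the flow without creating or destroying mass. For a matrix $G\in\mathbb R^{2\times4}$ of Frobenius norm $|G|\le1$, set

$$
\theta=G\Theta:\mathbb R^3\to\mathbb R^2 .
$$

Let $\eta\ge0$ be a smooth probability density, supported in the unit disc and positive on $\{|y|\le1/2\}$. For $0<\varepsilon\le1/2$, put $\eta_\varepsilon=\varepsilon^{-2}\eta(\cdot/\varepsilon)$ and

$$
\langle f\rangle(y)=\int_\Omega\eta_\varepsilon(y-\theta(x))f(x)\,dx .
$$

Given a weak solution, define the planar fields

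$$
\varrho=1+\langle\rho\rangle,\qquad j=\langle\rho\,D\theta\,u\rangle,\qquad w=j/\varrho,
$$

$$
\mathsf P=\langle P\,D\theta D\theta^\top\rangle,\qquad \mathsf R=\langle\rho\,(D\theta\,u)\otimes(D\theta\,u)\rangle-\frac{j\otimes j}{\varrho},\qquad \mathsf S=\langle D\theta\,\mathbb S\,D\theta^\top\rangle,
$$

$$
F_i=\langle(\rho u\otimes u+PI-\mathbb S):D^2\theta_i\rangle .
$$

Let $\mathbb D$ be the disc of radius $R+3$ centered at the origin. All the bracketed fields are supported in the disc of radius $R+2$.

**Proposition 5.** *The pair $(\varrho,w)$ satisfies the hypotheses of Lemma 4. Moreover, $\mathsf R$ is positive semidefinite and*

$$
\varrho\,a=-\nabla\cdot(\mathsf P+\mathsf R-\mathsf S)+F. \tag{5}
$$

*Proof.* Fix $y$. Testing the continuity equation with $\eta_\varepsilon(y-\theta(x))$ gives $\partial_t\varrho+\nabla\cdot j=0$. The field $\eta_\varepsilon(y-\theta(x))\nabla\theta_i(x)$ belongs to $C_c^2(\Omega)$. Testing the momentum equation with it gives

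$$
\partial_tj+\nabla\cdot\Big(\frac{j\otimes j}{\varrho}+\mathsf R+\mathsf P-\mathsf S\Big)=F,
$$

which is (5). These equations and (2) show that $j\in W^{1,2}(0,T;C^k)$ and $\varrho\in C^1([0,T];C^k)$ for every $k$. Finally, the Cauchy–Schwarz inequality gives $(j\cdot e)^2\le\langle\rho\rangle\langle\rho\,(e\cdot D\theta\,u)^2\rangle$ for every $e\in\mathbb R^2$, so $\mathsf R\succeq0$. ∎

### 3.1 Non-concentration

**Theorem 6.** *Let $I\subset(0,T)$ and $K\subset\Omega$ be compact. There are $C,r_0>0$ such that every finite-energy weak solution with initial energy at most $\bar E$ satisfies, for $0<r\le r_0$,*

$$
\int_I\sup_{x\in K}\Big(\int_{B_r(x)}P\Big)\Big(\int_{B_r(x)}\rho\Big)^{1/2}dt\le C\,r\log\frac1r. \tag{6}
$$

*If $\gamma>5/4$ and $0<\kappa<\frac{4\gamma-5}{4\gamma+2}$, then, with $C$ depending also on $\kappa$,*

$$
\int_I\sup_{x\in K}\int_{B_r(x)}\rho\;dt\le C\,r^{1+2\kappa}. \tag{7}
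$$

### 3.2 Stability and existence

**Theorem 7.** *Let $5/4<\gamma\le3/2$ and $0\le\delta_n\to0$. Let $(\rho_n,u_n)$ be finite-energy weak solutions with pressures $P_n=\rho_n^\gamma+\delta_n\rho_n^2$. Suppose that their data satisfy*

$$
\rho_{0,n}\to\rho_0\ \text{ in }L^1,\qquad m_{0,n}\to m_0\ \text{ in }\mathcal D'(\Omega),\qquad E_{\delta_n}[\rho_{0,n},m_{0,n}]\to E_0[\rho_0,m_0]<\infty .
$$

*Then, along a subsequence, $\rho_n\to\rho$ in $L^1(Q)$ and $u_n\rightharpoonup u$ in $L^2(0,T;H_0^1)$. The limit is a finite-energy weak solution with pressure $\rho^\gamma$ and data $(\rho_0,m_0)$.*

**Theorem 8.** *Let $\gamma>5/4$ and $T>0$. For all $(\rho_0,m_0)$ with $\rho_0\ge0$ and $E_0[\rho_0,m_0]<\infty$, the system (NS) with $P=\rho^\gamma$ has a finite-energy weak solution on $(0,T)$.*

## 4 The Non-Concentration Estimate

### 4.1 Preliminary Results

We write $\hat f(\xi)=\int e^{-i\xi\cdot y}f(y)\,dy$. The first lemma is classical [1, 23], and we recall its short proof.

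**Lemma 9.** *Let $\omega$ be a finite measure on $\mathbb R^d$ that gives mass at most $A\ell^\alpha$ to every closed ball of radius $\ell>0$. Then, for $g\in L^2(\omega)$ and $N>0$,*

$$
\int_{|\xi|\le N}|\widehat{g\omega}(\xi)|^2d\xi\le C_{d,\alpha}\,A\,N^{d-\alpha}\|g\|_{L^2(\omega)}^2 .
$$

*Proof.* We have

$$
\int e^{-|\xi|^2/N^2}|\widehat{g\omega}|^2d\xi=\pi^{d/2}N^d\iint e^{-N^2|y-z|^2/4}g(y)\overline{g(z)}\,d\omega(y)\,d\omega(z).
$$

Summing over dyadic shells gives $\sup_y\int e^{-N^2|y-z|^2/4}d\omega(z)\le CAN^{-\alpha}$. Now use $|g(y)g(z)|\le\frac12(|g(y)|^2+|g(z)|^2)$. ∎

The second lemma says that $\Theta$ keeps the Fourier decay of a three-dimensional $L^2$ function.

**Lemma 10.** *For a matrix field $\mathbb S\in L^2(\Omega)$, put*

$$
\mathfrak s(\zeta)=\int e^{-i\zeta\cdot\Theta(x)}D\Theta\,\mathbb S\,D\Theta^\top dx,\qquad\zeta\in\mathbb R^4 .
$$

*Then, for all $\xi\in\mathbb R^2$,*

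$$
\int_{|G|\le1}|\mathfrak s(G^\top\xi)|^2dG\le C(1+|\xi|)^{-3}\|\mathbb S\|_{L^2}^2. \tag{8}
$$

*Proof.* The identity $\chi(x)(x-x')=\big(\chi(x)x-\chi(x')x'\big)-\big(\chi(x)-\chi(x')\big)x'$ gives

$$
\chi(x)|x-x'|\le(1+R)|\Theta(x)-\Theta(x')|\qquad\text{for }x,x'\in\overline{B_R}. \tag{9}
$$

In particular, $\Theta$ is injective on $B_R$.

Let $\omega=\Theta_\sharp(\chi^3dx)$. Given a closed ball of radius $\ell$ in $\mathbb R^4$, let $U$ be its preimage in $\overline{B_R}$. If $\chi$ does not vanish identically on $U$, let $x_*$ maximize it there. By (9), $U$ lies within distance $C\ell/\chi(x_*)$ of $x_*$. Hence $\int_U\chi^3\le C\ell^3$, and Lemma 9 applies to $\omega$ with $d=4$ and $\alpha=3$.

Now $\mathfrak s=\widehat{g\omega}$, where $g\circ\Theta=\chi^{-3}D\Theta\,\mathbb S\,D\Theta^\top$ on $B_R$. Since $|D\Theta|^4\le C\chi^3$, we have $\|g\|_{L^2(\omega)}\le C\|\mathbb S\|_{L^2}$. Therefore

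$$
\int_{|\zeta|\le N}|\mathfrak s(\zeta)|^2d\zeta\le CN\|\mathbb S\|_{L^2}^2 .
$$

By rotation invariance we may assume $\xi=|\xi|e_1$, so that $G^\top\xi$ is $|\xi|$ times the first row of $G$. The left side of (8) is then at most

$$
C|\xi|^{-4}\int_{|\zeta|\le|\xi|}|\mathfrak s|^2d\zeta\le C|\xi|^{-3}\|\mathbb S\|_{L^2}^2 .
$$

For $|\xi|\le1$, use instead $|\mathfrak s|\le C\|\mathbb S\|_{L^2}$. ∎

### 4.2 Proof of Theorem 6

By compactness of $K$, it suffices to prove (6) with $K$ replaced by a small ball around the origin chosen in Section 3.

For

$$
G_0=\tfrac12\begin{pmatrix}0&1&0&0\\0&0&1&0\end{pmatrix}
$$

we have $D\theta D\theta^\top=\frac14I$ at $x=0$. By continuity, there are a ball $\mathcal G\subset\{|G|\le1\}$ around $G_0$ and a radius $R_1>0$ such that

$$
D\theta D\theta^\top\succeq\tfrac18I\qquad\text{for }G\in\mathcal G,\ |x|\le2R_1. \tag{10}
$$

Let $L$ be the Lipschitz constant of $\Theta$. Take $r\le\min\{R_1,1/(8L),1/2\}$ and $\varepsilon=4Lr$.

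Fix $G\in\mathcal G$. The mass $M$ of $\varrho$ on $\mathbb D$ is bounded by (2), so $|\mathcal C[\varrho_t]|\le C$. By (5) and an integration by parts, for almost every $t$,

$$
\int\varrho\,a\cdot\nabla\Phi=\underbrace{\int(\mathsf P+\mathsf R):dD^2\Phi}_{\text{Term A}}-\underbrace{\int\mathsf S:dD^2\Phi}_{\text{Term B}}+\underbrace{\int F\cdot\nabla\Phi}_{\text{Term C}}. \tag{11}
$$

We estimate the three terms in turn.

*Term A.* Both $\mathsf R$ and the singular part of $D^2\Phi$ are positive semidefinite and may be dropped. Positive semidefinite $2\times2$ matrices satisfy $X:Y\ge2\sqrt{\det X\det Y}$. Thus (3) gives

$$
\text{Term A}\ge c\int\sqrt{\det\mathsf P}\;\varrho^{1/2}\,dy .
$$

Let $|x_0|\le R_1$ and $|y-\theta(x_0)|\le\varepsilon/4$. For $x\in B_r(x_0)$ we have $|y-\theta(x)|\le\varepsilon/2$, hence $\eta_\varepsilon(y-\theta(x))\ge c\varepsilon^{-2}$. By (10),

$$
\mathsf P(y)\succeq c\varepsilon^{-2}\Big(\int_{B_r(x_0)}P\Big)I,\qquad \varrho(y)\ge c\varepsilon^{-2}\int_{B_r(x_0)}\rho .
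$$

Integrating over these $y$ and taking the supremum over $x_0$, we obtain

$$
\text{Term A}\ge\frac cr\,Y_r(t),\qquad Y_r(t):=\sup_{|x_0|\le R_1}\Big(\int_{B_r(x_0)}P\Big)\Big(\int_{B_r(x_0)}\rho\Big)^{1/2}. \tag{12}
$$

*Term B.* Since $\Phi$ is convex, $|D^2\Phi|\le\Delta\Phi$ as measures. Since $\Phi$ is $1$-Lipschitz, testing $\Delta\Phi$ with a cutoff function shows that it gives mass at most $C\ell$ to each disc of radius $\ell$. Lemma 9, with $d=2$ and $\alpha=1$, yields

$$
\int_{|\xi|\le N}\big|\widehat{1_{\mathbb D}D^2\Phi}\big|^2d\xi\le CN .
$$

Let $\mathcal R_1=\{|\xi|\le1\}$, and let $\mathcal R_N=\{N/2<|\xi|\le N\}$ for $N=2,4,8,\dots$. By Parseval's identity and the Cauchy–Schwarz inequality on each $\mathcal R_N$,

$$
|\text{Term B}|\le C\,V(t,G),\qquad V(t,G):=\sum_NN^{1/2}\Big(\int_{\mathcal R_N}|\hat{\mathsf S}|^2d\xi\Big)^{1/2}.
$$

This bound no longer involves $\Phi$, so we can average it over $G$. We have

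$$
\hat{\mathsf S}(\xi)=\hat\eta(\varepsilon\xi)\,G\,\mathfrak s(G^\top\xi)\,G^\top,\qquad |\hat\eta(\varepsilon\xi)|\le C(1+\varepsilon|\xi|)^{-1}.
$$

Hence (8) gives

$$
\int_{\mathcal G}\int_{\mathcal R_N}|\hat{\mathsf S}|^2d\xi\,dG\le CN^{-1}(1+\varepsilon N)^{-2}\|\mathbb S\|_{L^2}^2 .
$$

It follows that

$$
\int_{\mathcal G}V(t,G)\,dG\le C\|\mathbb S(t)\|_{L^2}\sum_N\frac1{1+\varepsilon N}\le C\|\nabla u(t)\|_{L^2}\log\frac1\varepsilon. \tag{13}
$$

*Term C.* Since $|\nabla\Phi|\le1$ and $|D^2\theta|\le C$, the bound (2) gives

$$
|\text{Term C}|\le C\big(1+\|\nabla u(t)\|_{L^2}\big).
$$

Choose a nonnegative $\psi\in C_c^\infty(0,T)$ equal to one on $I$. Substituting (11) and the three estimates into (4), we find

$$
\frac1r\int_IY_r\,dt\le C+C\int_0^TV(t,G)\,dt\qquad\text{for every }G\in\mathcal G .
$$

Averaging over $G$ and using (13) proves (6).

By Hölder's inequality, $\int_{B_r}P\ge cr^{3-3\gamma}\big(\int_{B_r}\rho\big)^\gamma$. So (6) implies

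$$
\int_I\Big(\sup_{x\in K}\int_{B_r(x)}\rho\Big)^{\gamma+1/2}dt\le Cr^{3\gamma-2}\log\frac1r .
$$

Since $\frac{3\gamma-2}{\gamma+1/2}=1+\frac{4\gamma-5}{2\gamma+1}$, Hölder's inequality in time gives (7). ∎

## 5 Stability and Existence

In this section $5/4<\gamma\le3/2$, and $\kappa$ is fixed as in Theorem 6. The outline follows [17, 7, 9]. The estimates for which those works need $\gamma>3/2$ are replaced by consequences of (7).

### 5.1 Preliminary Results

Call a pair $(\rho,u)$ *admissible* if $\rho\ge0$, if $\int(\rho+\rho|u|^2)\,dx$ is bounded in time, if $u\in L^2(0,T;H_0^1)$, and if (7) holds for all compact $I$ and $K$. The constants below depend only on these bounds.

**Lemma 11.** *Let $(\rho,u)$ be admissible, and let $I\subset(0,T)$ and $K\subset\Omega$ be compact. For small $r$ and all $g\in L^2(Q)$,*

$$
\int_I\!\int_K\rho|u|(x)\int_{B_r(x)}\frac{|g(y)|}{|x-y|^2}\,dy\,dx\,dt\le Cr^\kappa\|g\|_{L^2(Q)}, \tag{14}
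$$

$$
\int_I\!\int_K\rho|u|(x)\int_{B_r(x)}\frac{|u(x)-u(y)|}{|x-y|^3}\,dy\,dx\,dt\le Cr^\kappa. \tag{15}
$$

*Proof.* Let $K'\subset\Omega$ be a compact neighborhood of $K$. Put

$$
A_sg(x)=s^{-2}\int_{B_s(x)}|g|,\qquad \mathfrak m_s(t)=\sup_{y\in K'}\int_{B_s(y)}\rho .
$$

For small $s$, the Cauchy–Schwarz inequality and Fubini's theorem give

$$
\int_K\rho\,(A_sg)^2dx\le Cs^{-1}\mathfrak m_s(t)\|g(t)\|_{L^2}^2 .
$$

Using the bound on $\int\rho|u|^2$ and then (7), we obtain

$$
\int_I\!\int_K\rho|u|\,A_sg\le C\Big(s^{-1}\int_I\mathfrak m_s\,dt\Big)^{1/2}\|g\|_{L^2(Q)}\le Cs^\kappa\|g\|_{L^2(Q)} .
$$

Summing over $s=2^{-k}r$, $k\ge0$, proves (14).

For almost every $x$, the standard potential estimate for Sobolev functions reads

$$
s^{-3}\int_{B_s(x)}|u(x)-u(y)|\,dy\le C\int_{B_s(x)}\frac{|\nabla u(y)|}{|x-y|^2}\,dy .
$$

Apply (14) with $g=|\nabla u|$ and radius $s$, and sum again over $s=2^{-k}r$. This proves (15). ∎

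Let $\Gamma(x)=-1/(4\pi|x|)$. The next lemma is the usual identity for the effective viscous flux. We keep its two convective terms together as a commutator, because (15) controls their difference.

**Lemma 12.** *Let $(\rho,u)$ be admissible and satisfy the momentum equation with some pressure $P\in L^1_{\rm loc}(Q)$. Let $B\in L^\infty(Q)$ and $h\in L^2(Q)$ satisfy $\partial_tB+\nabla\cdot(Bu)=h$ in $(0,T)\times\mathbb R^3$. Then, for $\phi\in C_c^\infty(Q)$,*

$$
\iint\phi\,(P-\nu\nabla\cdot u)B=-\iint\mathbf g\cdot(\nabla\Gamma*B)-\iint\phi\,\rho u\cdot\mathcal N, \tag{16}
$$

*where*

$$
\mathbf g=(\partial_t\phi+u\cdot\nabla\phi)\rho u+(P-\nu\nabla\cdot u)\nabla\phi-\mu(\nabla\times u)\times\nabla\phi,
$$

$$
\mathcal N(x)=\int\Big[D^2\Gamma(x-y)\big(u(x)-u(y)\big)B(y)+\nabla\Gamma(x-y)h(y)\Big]dy .
$$

*Proof.* Let $\Gamma_s$ be a mollification of $\Gamma$ at scale $s$, and put $\Psi=\Gamma_s*B$. The field $\varphi=\phi\nabla\Psi$ belongs to $W^{1,2}(0,T;C_c^1(\Omega))$, so it is a valid test function. The equation for $B$ gives

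$$
(\partial_t+u\cdot\nabla)\nabla\Psi=(D^2\Gamma_s*B)u-D^2\Gamma_s*(Bu)+\nabla\Gamma_s*h .
$$

The right side is $\mathcal N$ with $\Gamma_s$ in place of $\Gamma$. Moreover,

$$
\int\mathbb S:\nabla\varphi=\nu\int(\nabla\cdot u)(\nabla\cdot\varphi)+\mu\int(\nabla\times u)\cdot(\nabla\phi\times\nabla\Psi).
$$

This proves (16) with $\Gamma_s$ on the right and with the mollification $\Delta\Psi$ of $B$ on the left. Uniformly in $s$, we have $|\nabla\Gamma_s(x)|\le C|x|^{-2}$ and $|D^2\Gamma_s(x)|\le C|x|^{-3}$. By Lemma 11 and dominated convergence, we may let $s\to0$. ∎

Split both kernels in $\mathcal N$ with a smooth cutoff that equals one on $B_{r/2}$ and is supported in $B_r$. This gives $\mathcal N=\mathcal N^{<r}+\mathcal N^{>r}$, where $\mathcal N^{>r}$ has smooth kernels. By Lemma 11,

$$
\iint|\phi|\,\rho|u|\,|\mathcal N^{<r}|\le Cr^\kappa\big(\|B\|_{L^\infty}+\|h\|_{L^2(Q)}\big). \tag{17}
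$$

### 5.2 Proof of Theorem 7

We pass to subsequences without relabeling, and denote weak limits by a bar. Put $m_n=\rho_nu_n$. By (2), the equations and the Arzelà–Ascoli theorem,

$$
\rho_n\to\rho\ \text{ in }C_w([0,T];L^\gamma),\qquad m_n\to m\ \text{ in }C_w([0,T];L^{2\gamma/(\gamma+1)}),\qquad u_n\rightharpoonup u\ \text{ in }L^2(0,T;H_0^1).
$$

Since $\gamma>6/5$, the embedding $L^\gamma\subset H^{-1}$ is compact, and so $m=\rho u$. The continuity equation and the initial values pass to the limit. The energy inequality passes to the limit by convexity.

By Theorem 6, the pairs $(\rho_n,u_n)$ are admissible with uniform constants. The mass of each ball converges at each time, so Fatou's lemma shows that $(\rho,u)$ is admissible too.

**Step 1: The convective term.** Let $f^r$ denote convolution of $f$ in space with an even mollifier supported in $B_r$. For $\phi\in C_c^\infty(Q)$, (15) gives

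$$
\iint|\phi|\,|m_n|\,|u_n-u_n^r|\le Cr^\kappa,
$$

and the same bound holds for $m$ and $u$. For fixed $r$, the functions $(\phi m_n)^r$ converge uniformly. Hence

$$
\iint\phi\,m_n\otimes u_n^r=\iint(\phi m_n)^r\otimes u_n\longrightarrow\iint\phi\,m\otimes u^r .
$$

Letting $r\to0$ and using the bound (2), we conclude that

$$
\rho_nu_n\otimes u_n\rightharpoonup\rho u\otimes u\qquad\text{against all functions in }C_c(Q). \tag{18}
$$

**Step 2: The pressure.** Take $b\in\mathcal B$ with $0\le b\le1$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Apply Lemma 12 to $(\rho_n,u_n)$ with $\phi\ge0$ and $B=b(\rho_n/k)$, where $k\ge1$. By (1), $|h|\le C1_{\{\rho_n\ge k\}}|\nabla u_n|$.

At each time, the set $\{\rho_n\ge k\}$ has measure at most $Ck^{-\gamma}$. Therefore

$$
\|\nabla\Gamma*B\|_{L^\infty}+\|B\|_{L^2}\le C\|B\|_{L^4}\le Ck^{-\gamma/4},\qquad \|h\|_{L^1}\le Ck^{-\gamma/2}\|\nabla u_n\|_{L^2}.
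$$

The field $\mathbf g$ is bounded in $L^1(Q)$, and

$$
|\mathcal N^{>r}(x)|\le Cr^{-3}\big(|u_n(x)|\,\|B\|_{L^1}+\|u_n\|_{L^2}\|B\|_{L^2}+\|h\|_{L^1}\big).
$$

Combining these bounds with (16) and (17), we obtain

$$
\iint_{\{\rho_n\ge2k\}}\phi\,P_n\le Cr^\kappa+Cr^{-3}k^{-\gamma/4}.
$$

Choosing first $r$ small and then $k$ large shows that the left side tends to zero as $k\to\infty$, uniformly in $n$. Thus $\rho_n^\gamma$ is locally equi-integrable, and $\delta_n\rho_n^2\to0$ in $L^1_{\rm loc}(Q)$. Together with (18), this shows that $(\rho,u)$ satisfies the momentum equation with pressure $\overline{\rho^\gamma}$.

**Step 3: The effective viscous flux.** Let $\tau$ be smooth and concave, with $\tau(z)=z$ on $[0,1]$ and $\tau=2$ on $[3,\infty)$. For $k\in\mathbb N$, put $\tau_k(z)=k\tau(z/k)$ and

$$
B_n=\tau_k(\rho_n),\qquad h_n=\big(\tau_k(\rho_n)-\rho_n\tau_k'(\rho_n)\big)\nabla\cdot u_n .
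$$

By (1), $B_n\to\overline{\tau_k}$ in $C_w([0,T];L^4)$. Consequently $B_nu_n\rightharpoonup\overline{\tau_k}\,u$ in $L^2(Q)$. We may also assume $h_n\rightharpoonup\bar h_k$ in $L^2(Q)$, so that

$$
\partial_t\overline{\tau_k}+\nabla\cdot(\overline{\tau_k}\,u)=\bar h_k\qquad\text{in }(0,T)\times\mathbb R^3. \tag{19}
$$

Lemma 12 therefore applies both to the sequence and to its limit. We compare the right sides of (16).

- The fields $\nabla\Gamma*B_n$ converge uniformly on $\overline Q$. By Steps 1 and 2, $\mathbf g_n\rightharpoonup\mathbf g$ against continuous functions. So the first integral converges.
- By (17), the contribution of $\mathcal N^{<r}$ is $O(r^\kappa)$, uniformly in $n$ and also for the limit.
- With smooth kernels $K_1$ and $K_2$, the contribution of $\mathcal N^{>r}$ is a sum of three integrals. They pair $\phi\,m_n\otimes u_n$ with $K_1*B_n$, then $B_nu_n$ with $K_1*(\phi m_n)$, and $h_n$ with $K_2*(\phi m_n)$. In each pair the first factor converges weakly and the second uniformly.

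Letting $n\to\infty$ and then $r\to0$, we see that the left sides of (16) converge. Since $\phi$ is arbitrary,

$$
\overline{\rho^\gamma\tau_k}-\overline{\rho^\gamma}\;\overline{\tau_k}=\nu\big(\overline{\tau_k\nabla\cdot u}-\overline{\tau_k}\,\nabla\cdot u\big)\qquad\text{a.e. in }Q. \tag{20}
$$

**Step 4: Oscillations of the density.** The remaining steps are Feireisl's argument [7]. We include them to show that they need no further restriction on $\gamma$.

For $y,z\ge0$ we have $(z^\gamma-y^\gamma)(\tau_k(z)-\tau_k(y))\ge|\tau_k(z)-\tau_k(y)|^{\gamma+1}$. By convexity and concavity, $\overline{\rho^\gamma}\ge\rho^\gamma$ and $\overline{\tau_k}\le\tau_k(\rho)$. Hence, for measurable $Q'\Subset Q$,

$$
\limsup_n\iint_{Q'}|\tau_k(\rho_n)-\tau_k(\rho)|^{\gamma+1}\le\iint_{Q'}\big(\overline{\rho^\gamma\tau_k}-\overline{\rho^\gamma}\;\overline{\tau_k}\big).
$$

In particular, both sides of (20) are nonnegative. Since $\tau_k$ is bounded, we may let $Q'$ increase to $Q$.

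Put $O_k=\limsup_n\|\tau_k(\rho_n)-\tau_k(\rho)\|_{L^{\gamma+1}(Q)}$. Weak lower semicontinuity gives $\|\overline{\tau_k}-\tau_k(\rho)\|_{L^{\gamma+1}}\le O_k$. Using (20) and $\gamma+1>2$,

$$
O_k^{\gamma+1}\le\nu\lim_n\iint\big(\tau_k(\rho_n)-\overline{\tau_k}\big)\nabla\cdot u_n\le CO_k .
$$

Thus $\sup_kO_k<\infty$.

**Step 5: Renormalization of the limit.** The bound in $L^\gamma$ gives

$$
\sup_t\|\overline{\tau_k}-\rho\|_{L^1}+\sup_t\|\tau_k(\rho)-\rho\|_{L^1}\le Ck^{1-\gamma}. \tag{21}
$$

Apply Lemma 3 to (19). By (21), $\rho\in C([0,T];L^1)$. To obtain (1) for $\rho$, it remains to show that $b'(\overline{\tau_k})\bar h_k\to0$ in $L^1(Q)$ for each $b\in\mathcal B$.

Suppose $b'=0$ on $[H,\infty)$, and set $U_k=\{\overline{\tau_k}\le H\}$. The function $f_{k,n}=\tau_k(\rho_n)-\rho_n\tau_k'(\rho_n)$ lies between $0$ and $\tau_k(\rho_n)1_{\{\rho_n\ge k\}}$. Therefore

$$
\|f_{k,n}\|_{L^1(Q)}\le Ck^{1-\gamma},\qquad \limsup_n\|f_{k,n}\|_{L^{\gamma+1}(U_k)}\le2O_k+CH .
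$$

By interpolation,

$$
\iint_{U_k}|\bar h_k|\le C\limsup_n\|f_{k,n}\|_{L^2(U_k)}\longrightarrow0\qquad\text{as }k\to\infty,
$$

as required.

**Step 6: Strong convergence.** Let $L_k(z)=z\int_1^z\tau_k(y)y^{-2}dy$, so that $zL_k'-L_k=\tau_k$. If $\tau_k$ is modified to vanish near zero, then $L_k$ becomes the sum of a linear function and an element of $\mathcal B$. We integrate (1) and the continuity equation for this modified function, and then remove the modification. This gives

$$
\int L_k(\rho(t))=\int L_k(\rho_0)-\int_0^t\!\!\int\tau_k(\rho)\nabla\cdot u ,
$$

and the same identity holds for each $\rho_n$. Subtracting, and using the sign of (20),

$$
\lim_n\int\big(L_k(\rho_n(t))-L_k(\rho(t))\big)=\int_0^t\!\!\int\big(\tau_k(\rho)\nabla\cdot u-\overline{\tau_k\nabla\cdot u}\big)\le\int_0^t\!\!\int\big(\tau_k(\rho)-\overline{\tau_k}\big)\nabla\cdot u .
$$

The difference $\tau_k(\rho)-\overline{\tau_k}$ is bounded in $L^{\gamma+1}(Q)$ by Step 4, and tends to zero in $L^1(Q)$ by (21). So the right side tends to zero as $k\to\infty$.

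We also have $|L_k(z)-z\log z|\le1_{\{z\ge k\}}\,z\log z$, and the densities are bounded in $L^\gamma$. Hence

$$
\limsup_n\int\rho_n\log\rho_n(t)\le\int\rho\log\rho(t)\qquad\text{for every }t .
$$

Together with weak convergence and the strict convexity of $z\log z$, this gives $\rho_n(t)\to\rho(t)$ in $L^1$. By dominated convergence, $\rho_n\to\rho$ in $L^1(Q)$. By Step 2, $\overline{\rho^\gamma}=\rho^\gamma$. All the conditions of Definition 1 now hold. ∎

### 5.3 Proof of Theorem 8

For $\gamma>3/2$ this is Theorem 2. For $5/4<\gamma\le3/2$, set

$$
\rho_{0,n}=\min(\rho_0,n),\qquad m_{0,n}=m_0\,\rho_{0,n}/\rho_0,\qquad\delta_n=n^{-3},
$$

with $m_{0,n}=0$ where $\rho_0=0$. The data converge in $L^1$. Their energies converge as well, by monotone convergence and because $\delta_n\int\rho_{0,n}^2\le|\Omega|/n$. Theorem 2 provides solutions with these data and with pressures $\rho^\gamma+\delta_n\rho^2$. By Theorem 7, a subsequence converges to the desired solution. ∎

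**Remark.** Estimate (6) holds for all $1<\gamma\le3/2$. The condition $\gamma>5/4$ is needed to make the exponent in (7) exceed one. Transport in three dimensions would formally replace the power $1/2$ in (6) by $1/3$, and the threshold by $7/6$. However, there would then be no projection to average over, and the proof of (13) would fail. We do not know whether existence holds for $1<\gamma\le5/4$.

## Appendix A: Proof of Lemma 4

Let $X_t$ be the flow of $w$, with $X_0=\mathrm{id}$. It preserves $\mathbb D$, and $\varrho_t=(X_t)_\sharp\varrho_0$. As a curve in $\mathcal H=L^2(\varrho_0;\mathbb R^2)$, it belongs to $W^{2,2}(0,T;\mathcal H)$, with $\ddot X_t=a(t,X_t)$.

Put $Z_t=\nabla\Phi_t(X_t)$. The map $t\mapsto Z_t$ is measurable, by the stability of optimal maps [25, Corollary 5.23], and $|Z_t|\le1$.

For every $s$, the pair $(X_{t+s},Z_t)$ couples $\varrho_{t+s}$ with $\sigma$. This coupling is optimal when $s=0$. Thus $\mathcal C[\varrho_{t+s}]\ge(X_{t+s},Z_t)_{\mathcal H}$, with equality at $s=0$, and therefore

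$$
\frac{\mathcal C[\varrho_{t+s}]-2\,\mathcal C[\varrho_t]+\mathcal C[\varrho_{t-s}]}{s^2}\ge\Big(\frac{X_{t+s}-2X_t+X_{t-s}}{s^2},\,Z_t\Big)_{\mathcal H}.
$$

Multiply by $\psi(t)$ and integrate in $t$. On the left, move the second difference onto $\psi$. On the right, the second difference converges to $\ddot X$ in $L^2_{\rm loc}(0,T;\mathcal H)$. Since $(\ddot X_t,Z_t)_{\mathcal H}=\int\varrho\,a\cdot\nabla\Phi_t$, letting $s\to0$ gives (4). ∎

## References

1. S. Agmon and L. Hörmander. Asymptotic properties of solutions of differential equations with simple characteristics. *J. Analyse Math.* 30, 1976.
2. Y. Brenier. Polar factorization and monotone rearrangement of vector-valued functions. *Comm. Pure Appl. Math.* 44, 1991.
3. D. Bresch and P.-E. Jabin. Global existence of weak solutions for compressible Navier–Stokes equations: thermodynamically unstable pressure and anisotropic viscous stress tensor. *Ann. of Math.* 188, 2018.
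4. J. A. Carrillo, Y.-P. Choi and O. Tse. Convergence to equilibrium in Wasserstein distance for damped Euler equations with interaction forces. *Comm. Math. Phys.* 365, 2019.
5. S. Chen, Q. Li, O. Tse and S. J. Wright. Accelerating optimization over the space of probability measures. arXiv:2310.04006, 2023.
6. R. J. DiPerna and P.-L. Lions. Ordinary differential equations, transport theory and Sobolev spaces. *Invent. Math.* 98, 1989.
7. E. Feireisl. On compactness of solutions to the compressible isentropic Navier–Stokes equations when the density is not square integrable. *Comment. Math. Univ. Carolin.* 42, 2001.
8. E. Feireisl. Compressible Navier–Stokes equations with a non-monotone pressure law. *J. Differential Equations* 184, 2002.
9. E. Feireisl, A. Novotný and H. Petzeltová. On the existence of globally defined weak solutions to the Navier–Stokes equations. *J. Math. Fluid Mech.* 3, 2001.
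10. J. Frehse, S. Goj and M. Steinhauer. $L^p$-estimates for the Navier–Stokes equations for steady compressible flow. *Manuscripta Math.* 116, 2005.
11. R. J. McCann. A convexity principle for interacting gases. *Adv. Math.* 128, 1997.
12. X. Hu. Weak solutions for compressible isentropic Navier–Stokes equations in three dimensions. *Arch. Ration. Mech. Anal.* 242, 2021.
13. X. Hu and G. Wu. Hausdorff dimension of concentration for isentropic compressible Navier–Stokes equations. *Arch. Ration. Mech. Anal.* 234, 2019.
14. S. Jiang and P. Zhang. On spherically symmetric solutions of the compressible isentropic Navier–Stokes equations. *Comm. Math. Phys.* 215, 2001.
15. S. Jiang and C. Zhou. Existence of weak solutions to the three-dimensional steady compressible Navier–Stokes equations. *Ann. Inst. H. Poincaré Anal. Non Linéaire* 28, 2011.
16. Q. Lei and X. Song. Global well-posedness and large-time behavior of strong solutions to the two-dimensional full compressible Navier–Stokes equations with large initial data and vacuum at infinity. arXiv:2611.37646, 2026.
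17. P.-L. Lions. *Mathematical Topics in Fluid Mechanics, Vol. 2: Compressible Models.* Oxford University Press, 1998.
18. J. Lu. A sharp hypocoercive entropy decay estimate for underdamped Langevin dynamics. arXiv:2605.01933, 2026.
19. A. Novotný and I. Straškraba. *Introduction to the Mathematical Theory of Compressible Flow.* Oxford University Press, 2004.
20. F. Planchon and L. Vega. Bilinear virial identities and applications. *Ann. Sci. Éc. Norm. Supér.* 42, 2009.
21. P. I. Plotnikov and W. Weigant. Isothermal Navier–Stokes equations and Radon transform. *SIAM J. Math. Anal.* 47, 2015.
22. D. Serre. Divergence-free positive symmetric tensors and fluid dynamics. *Ann. Inst. H. Poincaré Anal. Non Linéaire* 35, 2018.
23. R. S. Strichartz. Fourier asymptotics of fractal measures. *J. Funct. Anal.* 89, 1990.
24. A. Vasseur and C. Yu. Existence of global weak solutions for 3D degenerate compressible Navier–Stokes equations. *Invent. Math.* 206, 2016.
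25. C. Villani. *Optimal Transport: Old and New.* Springer, 2009.
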